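\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\acal{\mathcal{A}}
\def\bcal{\mathcal{B}}
\def\ccal{\mathcal{C}}
\def\fcal{\mathcal{F}}
\def\tcal{\mathcal{T}}
\def\wcal{\mathcal{W}}
\def\wh{\widehat}
\def\wt{\widetilde}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Spec}{Spec}

\title{When quiver Hecke algebras generate\\ the Fukaya category of a Coulomb branch}
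\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aganagic, Danilenko, Li, Shende and Zhou embedded the cylindrical KLRW category of a quiver into the Fukaya--Seidel category of its multiplicative Coulomb branch, and conjectured that the image generates. We decide this conjecture for every ADE quiver, dimension vector and framing. It holds exactly when the framing satisfies a minuscule condition, which is automatic in type A. In these cases the embedding is an equivalence, and gives homological mirror symmetry. In the remaining cases, the smallest of which is of type $D_4$, the conjecture is false.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be an oriented Dynkin diagram of type ADE. Fix a dimension vector $\vec d$ with $d:=\sum d_i>0$, and a finite set $F$ of red points on a circle, each labelled by a vertex of $\Gamma$. Two categories are attached to these data.
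\begin{itemize}
\item The cylindrical KLRW category has as objects the configurations $\theta$ of black points on the circle, $d_i$ of them labelled $i$. Its morphisms are dotted strand diagrams, modulo the relations of \cite[Figure 1]{ADLSZ}. We work over $\C$ and set the parameters $\hbar,\eta$ equal to $1$. We write $A$ for the endomorphism algebra of a sum of representatives of the finitely many isotopy classes of objects.
\item The multiplicative Coulomb branch $Y=\mathcal M^\times(\Gamma,\vec d)$ of \cite{BFN} is a smooth affine variety of dimension $n=2d$. The red points determine a function $\wcal:Y\to\C$. We write $\Fuk(Y,\wcal)$ for the perfect modules over the wrapped Fukaya category of $Y$, stopped at a fiber of $\wcal$.
\end{itemize}
Aganagic, Danilenko, Li, Shende and Zhou associate to each $\theta$ a Lagrangian $\tcal_\theta\subset Y$. Their main theorem \cite[Theorem 1.7]{ADLSZ} is that $\theta\mapsto\tcal_\theta$ extends to a fully faithful functor
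\begin{equation}\label{embedding}
\Perf A\hookrightarrow\Fuk(Y,\wcal).
\end{equation}
They conjecture that the $\tcal_\theta$ generate \cite[Conjecture 1.8]{ADLSZ}. Since $\tcal_\theta$ has nontrivial summands once some $d_i\ge2$, we always understand generation to allow passing to summands. In this article we determine when \eqref{embedding} is an equivalence.

\subsection{Generation}

Let $\alpha_i$ and $\varpi_i$ be the simple roots and fundamental weights of $\Gamma$, and put $\alpha=\sum d_i\alpha_i$.

\begin{definition}
We say $F$ is {\bf $\vec d$-minuscule} if there is no label $i$ of a red point, and no $\beta$ in the root lattice with $0<\beta\le\alpha$, such that $\varpi_i-\beta$ is dominant.
\end{definition}

\begin{theorem}\label{main}
The following are equivalent.
\begin{enumerate}[(1)]
\item The embedding \eqref{embedding} is an equivalence.
\item The algebra $A$ has finite global dimension.
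\item $F$ is $\vec d$-minuscule.
\end{enumerate}
\end{theorem}

Condition (3) holds for all $\vec d$ when the red labels are minuscule weights. So the conjecture is true for all data of type A, including the $\mathfrak{sl}_2$ theory which gives Khovanov homology, and for all minuscule framings in types D and E. Condition (3) fails for $\Gamma=D_4$, with $\alpha$ the highest root and a red point labelled by the trivalent vertex. There the conjecture is false.

The Fukaya category is homologically smooth, so (1) implies (2). The implication (2)$\Rightarrow$(3) is algebraic, and is proved in Section \ref{s:klrw}.

The main work is (3)$\Rightarrow$(1). We do not find a skeleton or a set of thimbles. Instead we compare the inverse dualizing bimodules of the two sides of \eqref{embedding}. The comparison map is multiplication by a central element $J\in A$, a kind of Jacobian. A circle action rotating $\wcal$ shows that $J$ has degree zero. Deforming the disk counts of \cite{ADLSZ} by the holomorphic symplectic form shows that $J$ is generically invertible. Together these force $J$ to be a nonzero constant, and then $\Perf A$ is a direct factor of $\Fuk(Y,\wcal)$. Finally, $Y$ and the fiber of $\wcal$ are log Calabi--Yau, and this rules out a second factor.

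\subsection{Homological mirror symmetry}

Let $X$ be the partial resolution of the additive Coulomb branch of the framed quiver given by a generic flavor cocharacter \cite{BFN-line}. Combining Theorem \ref{main} with Webster's tilting generator, we obtain the equivalence predicted by Aganagic \cite{Ag2}.

\begin{corollary}\label{hms}
If $F$ is $\vec d$-minuscule, then $D^b\Coh(X)\cong\Fuk(Y,\wcal)$.
\end{corollary}

Removing the stop gives a statement with no hypothesis.

\begin{corollary}\label{hms0}
The fully wrapped category $\Fuk(Y)$ is equivalent to $D^b\Coh$ of the open subset of the unframed additive Coulomb branch on which all Cartan coordinates are nonzero.
\end{corollary}

\begin{remark}
Since \cite{ADLSZ}, LePage and Shende have matched the braid group actions under \eqref{embedding} for $\mathfrak{sl}_2$ \cite{LS}, and van de Kreeke has approached the Floer calculation by deformation theory \cite{vdK}. Aganagic's recent \cite{Ag3} works with the subcategory split-generated by the $\tcal_\theta$. We know of no earlier proof of generation with the superpotential in a nonabelian case, and of no earlier counterexample. Without a superpotential, mirror symmetry is known for multiplicative hypertoric varieties \cite{GMW} and for a large class of cluster varieties \cite{HS}. Some instances of Corollary \ref{hms0} overlap with those results.
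\end{remark}

\begin{remark}
The plan of splitting off a smooth subcategory, and then showing that $HH^0$ has no idempotents, comes from the automatic generation theorems of Ganatra \cite{G2} and Pomerleano \cite{Pom}, which build on Abouzaid's criterion \cite{Ab}. They obtain the splitting from properness, absolute or over $SH^0$. We have no such finiteness here, and the computation of $J$ replaces it.
\end{remark}

We use the results of \cite{ADLSZ}, including their description of wrapping, as input. We do not treat quivers outside ADE type, nor do we compute $\Fuk(Y,\wcal)$ when (3) fails.

\section{Review of wrapped Fukaya categories}

\subsection{Bimodules}

All functors and tensor products are derived. A category $\bcal$ is smooth if its diagonal bimodule is perfect; we then write $\bcal^!$ for the dual bimodule. Let $\acal\subset\bcal$ be a full subcategory, with both smooth. Put $\Pi=\bcal\otimes_\acal\bcal$, and let $\mu:\Pi\to\bcal$ be composition. The bimodule $\Pi$ is perfect, with dual $\bcal\otimes_\acal\acal^!\otimes_\acal\bcal$. Restricting $\mu^!$ to $\acal$ gives a map
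\[
\rho:\bcal^!|_\acal\to\acal^!.
\]

\begin{lemma}\label{split}
If $\rho$ is an isomorphism, then $\Perf\bcal$ is the product of $\Perf\acal$ and another category.
\end{lemma}
\begin{proof}
The composite $\bcal\otimes_\acal(\bcal^!|_\acal)\otimes_\acal\bcal\to\bcal^!\to\Pi^!$ is the map induced from $\rho$, so it is invertible. Thus $\mu^!$ is a split epimorphism, and $\mu$ is a split monomorphism. The projector onto $\Pi$ is an idempotent in $HH^0(\bcal)$, and decomposes $\Perf\bcal$ into two factors. A perfect module $L$ lies in the first exactly when $\Pi\otimes_\bcal L\to L$ is invertible, that is, when $L\in\Perf\acal$.
\end{proof}

Recall that $HH^*(\bcal)=\bcal^!\otimes_{\bcal^e}\bcal$, and that restriction to $HH^*(\acal)$ is induced by $\mu^!$. Hence, given an isomorphism $\bcal\cong\bcal^![n]$, the composite
\begin{equation}\label{cardy}
HH_0(\acal)\to HH_0(\bcal)\cong HH^n(\bcal)\to HH^n(\acal)
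\end{equation}
is induced by the bimodule map $\acal\cong\bcal^![n]|_\acal\xrightarrow{\rho}\acal^![n]$.

\subsection{Structural results}

Let $M$ be a graded Weinstein manifold of real dimension $2m$, and $\sigma$ a Weinstein hypersurface at infinity. We use the following facts.

\begin{enumerate}[(W1)]
\item \cite{GPS2} The category $\Fuk(M,\sigma)$ is smooth. The K\"unneth functor identifies its perfect bimodules with the category of $(M^-,\sigma)\times(M,\sigma)$. For a negative pushoff $\Delta^-$ of the diagonal, $\Hom(\Delta^-,-)$ is the diagonal bimodule \cite[Proposition 1.6, Corollary 1.18]{GPS2}. The category $\Fuk(M)$ is the quotient of $\Fuk(M,\sigma)$ by the image of the Orlov functor $\iota:\Fuk(\sigma)\to\Fuk(M,\sigma)$.
\item \cite[Theorem 1.3]{Syl} Suppose the positive pushoff of $\sigma$ is isotopic to the negative pushoff in the complement of $\sigma$. Then $\iota$ has a left adjoint $\iota^L$, and there is an exact triangle $\iota^L\iota\to\mathrm{id}\to\mathsf M[2]$, where $\mathsf M$ is the monodromy of the isotopy.
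\item \cite{G1,CDGG} For $\bcal=\Fuk(M)$, the maps
\[
HH_{m-*}(\bcal)\xrightarrow{OC}SH^*(M)\xrightarrow{CO}HH^*(\bcal)
\]
are isomorphisms, and $CO$ is multiplicative. Their composite is the duality defined by an isomorphism $\bcal\cong\bcal^![m]$.
\item \cite{Ab,Sei} The ring map $H^*(M)\to SH^*(M)$ sends the Poincar\'e dual of a brane $L$ to $OC(1_L)$. For a closed two-form $\omega$, the class $CO[\omega]$ is that of the deformation over $\C[\epsilon]/\epsilon^2$ which weights each disk by $1+\epsilon\int\omega$. Here the integral is corrected by chosen primitives of $\omega$ on the branes, which for us are contractible.
\end{enumerate}

Call an algebraic volume form {\bf logarithmic} if it has at most simple poles on a normal crossings compactification. The property is birational, and may be checked on a finite cover. The next lemma is a standard consequence of \cite{GP}; compare \cite{Pom}.

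\begin{lemma}\label{idempotents}
Let $M$ be a connected smooth affine variety, graded by a nowhere vanishing logarithmic volume form. Then $SH^{<0}(M)=0$, and $SH^0(M)$ has no idempotents other than $0$ and $1$.
\end{lemma}
\begin{proof}
By \cite[Theorem 1.1]{GP} there is a multiplicative spectral sequence converging to $SH^*(M)$, with $E_1=\bigoplus_vH^*(S_v)t^v$. Here $v$ runs over vectors of winding numbers around the boundary divisors, $S_v$ is a torus bundle over the corresponding stratum, and $S_0=M$. The filtration is by a positive linear function of $v$. The degree of $xt^v$ is $\deg x+2\sum(1-a_j)v_j$, where the $a_j$ are the pole orders of the form, and $(xt^v)^2=x^2t^{2v}$.

As $a_j\le1$, there is nothing in negative degree. So $\mathrm{gr}\,SH^0$ is a subring of the degree zero part of $E_1$. No nonzero element of that ring squares to zero, as one sees from its lexicographically largest $v$. An idempotent of positive filtration level would have a leading term of square zero. Hence every idempotent comes from $H^0(M)=\C$.
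\end{proof}

\subsection{The Lagrangians $\tcal_\theta$}

Let $I$ be the set of $d$ black strands, $\mathbf T=(\C^*)^I$, and $W=\prod S_{d_i}$. The Coulomb branch is irreducible and flat over $\mathbf T/W$. Let $\wt Y$ be its base change to $\mathbf T$. We take the following from \cite{ADLSZ}.

\begin{enumerate}[(C1)]
\item (\S\S2--3) Over the complement $\mathbf T_O$ of the root and matter hyperplanes, $\wt Y$ is $\wt Y_O=(\C^*)^I\times\mathbf T_O$, with $W$-equivariant coordinates $x_a,y_a$. We have $\wcal=\sum u_a$, where $u_a$ is $x_a^{-1}$ times a function of $y$. The brane $\tcal_\theta$ is the image of $\{\arg u_a=0,\ \arg y_a=\theta_a\}$.

The framing hyperplanes are not special for $Y$ itself. Near a generic point of one of the other hyperplanes $y_a=y_b$, after rescaling the $x$'s by invertible functions of $y$, the space $\wt Y$ has one of two forms.
\begin{itemize}
\item Adjacent labels: $x_ax_b$ and the remaining $x_c$ are units, and $\wt Y$ is given by $x_ar=y_a-y_b$ for a further coordinate $r$.
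\item Equal labels: all $x_c$ are units, and the coordinate $x_a$ is replaced by $(x_a/x_b-1)/(y_a/y_b-1)$.
\end{itemize}
\item (\S\S5.3, 7.1, 8.1) The $\tcal_\theta$ have cofinal wrappings which are products of curves in the $u$- and $y$-planes. Their intersection points lie in degree zero, and are labelled by taut strand diagrams with a weight on each strand. The weight is the winding number in $u$, and corresponds to the number of dots.

The number $\ell$ of crossings between strands of equal label defines a filtration. It is respected by products and continuation maps, and agrees with the same filtration on $A$. The weighted diagrams are a basis of the associated graded. There, the product of a diagram with a vertical diagram is their concatenation, and is computed by a single triangle lying in $\wt Y_O/W$.
\item (\S6) The units $\prod_ax_a$ and $\prod_{a\text{ labelled }i}y_a$ give classes in $H^1(Y)$, hence gradings $q$ and $q_i$ on Floer homology. Elementary diagrams are homogeneous. We normalize so that a dot has $q$-degree $1$. The $q_i$-degree is the total winding of the strands labelled $i$.
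\end{enumerate}

\section{The KLRW category}\label{s:klrw}

\subsection{Polynomial representation}

Let $P=\C[z_a:a\in I]$ be the ring of dots, $K$ its fraction field, and $\wh W=\Z^I\rtimes W$. We write $v^\lambda$ for $\lambda\in\Z^I$ viewed in a group ring. Lift the $k$-th red point to $r_k\in\R$, and fix complex parameters $t$ and $c_k$. The group $\wh W$ acts on $\R^I$ as usual. It acts on $\Spec P$ with $\lambda$ translating by $t\lambda$. For each $m\in\Z$ there are {\bf walls} $h\subset\R^I$, with associated functions $\phi_h\in P$:
\[
\begin{array}{llll}
\text{root:}&\theta_a-\theta_b=m,&\phi_h=z_a-z_b-tm,&a,b\text{ of equal label};\\
\text{matter:}&\theta_a-\theta_b=m,&\phi_h=z_a-z_b-tm,&\text{labels joined by }a\to b;\\
\text{matter:}&\theta_a-r_k=m,&\phi_h=z_a-t(c_k+m),&a,k\text{ of equal label}.
\end{array}
\]
Define a category $\ccal$ whose objects are the points of $\R^I$ on no wall. The morphisms $\ccal(\theta,\theta')\subset K\rtimes\wh W$ from $\theta$ to $\theta'$ are generated, under sums and products, by the following.
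\begin{enumerate}[(a)]
\item $P\subset\ccal(\theta,\theta)$, and $w\in\ccal(\theta,w\theta)$ for $w\in\wh W$.
\item $1\in\ccal(\theta,\theta')$, if no matter wall separates $\theta$ from $\theta'$. If exactly one matter wall $h$ does, we take $1$ or $\phi_h$, according as the left side of its equation increases or decreases.
\item $\partial_h=\phi_h^{-1}(s_h-1)\in\ccal(\theta,\theta)$, if the alcove of $\theta$ has a facet on the root wall $h$. Here $s_h\in\wh W$ is the reflection.
\end{enumerate}
At $t=0$ this is the cylindrical KLRW category, up to the signs of the crossings. For $t\ne0$ it is Webster's quantization \cite{Web1,Web2}. In either case the usual basis theorem holds \cite{KL,Web1}: $\ccal(\theta,\theta')$ is a free left $P$-module on taut diagrams $D_w$, one for each $w\in\wh W$. Moreover $D_w$ is $w$ times a product of factors $\pm\phi_h^{\pm1}$, plus terms with smaller $\ell$. The structure constants are polynomial in $t$.

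Take $t=0$. Invert the central element $\delta=\prod_az_a\prod_{a\ne b}(z_a-z_b)$, and denote the results by $P^\circ$ and $A^\circ$. All objects become isomorphic, with endomorphism algebra $P^\circ\rtimes\wh W$. Since $W$ acts freely on $\Spec P^\circ$, the algebra $A^\circ$ is Morita equivalent to its center
\[
R^\circ=P^\circ[\Z^I]^W,
\]
which is smooth of dimension $n$. The $z_a$ and $v^\lambda$ are homogeneous for the gradings of (C3).

\subsection{The minuscule case}

\begin{proposition}\label{ACY}
Suppose $F$ is $\vec d$-minuscule. Then $X$ is smooth, $\Perf A\cong D^b\Coh(X)$, and $A$ is homologically smooth. There is a bimodule isomorphism $\tau_A:A^![n]\to A$ of $q$-degree $d$ and $q_i$-degrees $0$.
\end{proposition}
\begin{proof}
Let $i_1,\dots,i_N$ be the red labels, and $\nu_0=\sum\varpi_{i_k}-\alpha$. By \cite{BFN-line}, $X$ is the convolution diagram over a generalized slice. It classifies chains $E_0,\dots,E_N$ of bundles on $\mathbb P^1$, for the adjoint group of type $\Gamma$, framed at $\infty$. Successive bundles differ by a modification at $0$ of dominant type $\nu_k\le\varpi_{i_k}$. The bundle $E_0$ is trivial, and $E_N$ has a Borel reduction, compatible with the framing, of degree prescribed by $\nu_0$.

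Such a reduction exists only if $\nu_0\le\sum_{k\ge1}\nu_k$. Hence $\varpi_{i_k}-\nu_k\le\alpha$, and the hypothesis gives $\nu_k=\varpi_{i_k}$ for all $k\geq 1$. We now argue as in \cite{Zhou}. Triviality of $E_0$ is an open condition. So $X$ is open in an iterated bundle of smooth affine Grassmannian orbits over the smooth stack of framed Borel bundles. Thus $X$ is smooth.

When $X$ is smooth, Webster constructs a tilting generator \cite[Theorem A]{Web1}, whose endomorphism algebra is $A$ \cite{Web2}. The resulting equivalence is linear over the center. As $X$ is symplectic of dimension $n$, its volume form gives $\tau_A$. Over $\Spec R^\circ$ this form is a constant multiple of $\prod_adz_a\wedge d\log v_a$ \cite{BFN}, which has the stated degrees.
\end{proof}

\subsection{Localization}

For $p\in\Spec P$, let $\wh W_p$ be its stabilizer. Define $\ccal_p$, on the same objects as $\ccal$, by (a)--(c), using only the group $\wh W_p$ and the walls with $\phi_h(p)=0$. We call these the local walls. The next lemma is a form of the description of Gelfand--Tsetlin modules in \cite{KTWWY,Web1}.

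\begin{lemma}\label{localization}
Suppose $\ccal$ has global dimension at most $N$. Let $L,L'$ be $\ccal_p$-modules whose values are finite dimensional and supported at $p$. Then $\Ext^m_{\ccal_p}(L,L')=0$ for $m>N$.
\end{lemma}
\begin{proof}
Let $\wh P$ be the completion of $P$ at $p$. The group $\wh W_p$ acts on $P$ through a finite group. Its invariants $S$ are central in $\ccal_p$, and $\wh P=\wh S\otimes_SP$. So $\wh\ccal_p:=\wh P\otimes_P\ccal_p$ is a flat central base change of $\ccal_p$, and we may compute the Ext groups over it. We claim that, inside $\wh P\otimes_P(K\rtimes\wh W)$,
\begin{equation}\label{unroll}
\wh P\otimes_P\ccal(\theta,\theta')=\bigoplus_{w\in\wh W_p\backslash\wh W}\wh\ccal_p(w\theta,\theta')\,w .
\end{equation}

For the inclusion $\subset$, it is enough to see that the right side is stable under right multiplication by the generators. Conjugation by $w$ permutes the generators. Those of type (a) cause no difficulty, and those of type (b) lie in $\ccal_p$, as does $\partial_h$ for local $h$. If $h$ is not local, then $\phi_h$ is a unit of $\wh P$, and each term of $\partial_h=\phi_h^{-1}s_h-\phi_h^{-1}$ preserves the right side.

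For the inclusion $\supset$, note that each element of the left side lies in a finitely generated $\wh P$-module stable under right multiplication by $P$. Since $\wh P$ is complete, this module decomposes according to its right support. The term involving $w$ has right support $w^{-1}p$. So the left side is the sum of its components along the cosets $\wh W_pw$.

The components along the identity coset are closed under composition. They contain the generators of $\ccal_p$, because crossing a wall which is not local contributes only a unit of $\wh P$. In particular, we may move $\theta$ next to any facet of its local alcove. Right multiplication by $w$ gives the other summands, proving \eqref{unroll}.

Tensoring with the bimodule \eqref{unroll} is a functor from $\ccal$-modules to $\wh\ccal_p$-modules. By the left side it is $M\mapsto\wh P\otimes_PM$, so it is exact. By the right side it preserves projectives. The module coinduced from $L$ has values $\prod_wL(w\theta)$, and contains the submodule $M(\theta)=\bigoplus_wL(w\theta)$. The $w$-th summand is supported at $w^{-1}p$, so the counit $\wh P\otimes_PM\to L$ is an isomorphism. Hence $L$ has projective dimension at most $N$ over $\wh\ccal_p$.
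\end{proof}

\subsection{The non-minuscule case}

That planar KLR algebras outside finite type can have infinite global dimension is due to McNamara \cite{McN}. We locate such an algebra inside a quantization of $A$.

\begin{proposition}\label{infinite}
If $F$ is not $\vec d$-minuscule, then $A$ has infinite global dimension.
\end{proposition}
\begin{proof}
Choose a red point, with label $i$, and $0<\beta\le\alpha$ with $\varpi_i-\beta$ dominant. Dominance says that
\begin{equation}\label{dominant}
(\gamma,\beta)\le\gamma_i\qquad\text{for all }\gamma=\textstyle\sum\gamma_j\alpha_j\ge0 .
\end{equation}
Suppose $A$ has global dimension at most $N$.

\emph{Step 1: discarding strands.} Let $A'$ be the cylindrical KLRW algebra for $(\Gamma,\beta,F)$. Grade it so that a dot has degree $2$, a crossing of equal black labels has degree $-2$, and a crossing of a matter wall has degree $1$. Choose $I'\subset I$ of dimension vector $\beta$. Take $t=0$, and let $p$ have coordinates zero on $I'$ and distinct and nonzero elsewhere. Then $\ccal_p$ is Morita equivalent to $A'\otimes\C[z_a,v_a^{\pm1}:a\notin I']$. By Lemma \ref{localization} and the K\"unneth formula, $\Ext^{>N}_{A'}$ vanishes between finite dimensional graded modules.

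\emph{Step 2: quantizing.} Let $m_j$ be the number of red points labelled $j$, and $j(a)$ the label of $a$. If $w$ has translation part $\lambda$, the degree of $D_w$ in $A'$ differs by a bounded amount from
\[
Q(\lambda)=\sum_am_{j(a)}|\lambda_a|+\sum_{a\to b}|\lambda_a-\lambda_b|-2\sum_{\{a,b\}:\,j(a)=j(b)}|\lambda_a-\lambda_b| .
\]
This is the sum, over $s\ge1$, of the values of $Q$ on the indicator vectors of $\{\lambda_a\ge s\}$ and $\{\lambda_a\le-s\}$. On the indicator of a nonempty set of dimension vector $\gamma$, inequality \eqref{dominant} gives
\[
Q=\textstyle\sum m_j\gamma_j-(\gamma,\beta-\gamma)\ge(\gamma,\gamma)\ge2 .
\]
So $Q(\lambda)\ge2\max|\lambda_a|$. Hence $A'$ is bounded below, with finite dimensional graded pieces. Such an algebra has finite dimensional graded simple modules and minimal graded resolutions. Step 1 therefore bounds its graded global dimension by $N$.

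Let $\ccal'$ be the category for $(\Gamma,\beta,F)$ with $t=1$. Take $c_k=0$ for the chosen red point and $c_k=1/2$ for the others. By the basis theorem, $\ccal'$ has an exhaustive filtration, bounded below, with associated graded $A'$. Graded projective resolutions lift to filtered ones, as in \cite[\S7.6]{MR}. So $\ccal'$ has global dimension at most $N$.

\emph{Step 3: unrolling.} Apply Lemma \ref{localization} to $\ccal'$ at $p=0$. The stabilizer is the finite Weyl group. The local walls are those with $m=0$ which involve no other red point. So $\ccal'_p$ is the planar KLRW category with one red strand.

We can describe its algebra $B$ as follows. Add to $\Gamma$ a vertex $0$ joined to $i$, and let $H(\cdot)$ denote the KLR algebras of the enlarged quiver. Then $B$ is the quotient of $H(\alpha_0+\beta)$ by the dot on the strand labelled $0$. Let $Z$ be the cyclotomic quotient of $H(\alpha_0+\beta)$ for the fundamental weight $\varpi_0$. It is the quotient of $B$ by the idempotents of all words not beginning with $0$. It is finite dimensional, so the dots are nilpotent. Thus $\Ext_B^{>N}$ vanishes between finite dimensional $Z$-modules.

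\emph{Step 4: the cyclotomic quotient.} We claim that $\Ext_Z=\Ext_B$ on $Z$-modules. For a module $M$ over a cyclotomic quotient, Kang and Kashiwara \cite[\S4]{KK} give an exact sequence
\[
0\to H(\alpha_j)\circ M\to M\circ H(\alpha_j)\to\mathsf F_jM\to0,
\]
where $\circ$ is induction and $\mathsf F_j$ is cyclotomic induction. Let $e$ be the idempotent of a word beginning with $0$. Apply the sequence to the remaining letters in turn. Since induction is exact, the kernel of $Be\to Ze$ is filtered by $B$-modules $H(\alpha_j)\circ M'$ with $j\ne0$. By adjunction these have no Ext groups into a $Z$-module $L$, as the relevant restriction of $L$ is zero. Hence $\Ext_B^{>0}(Ze,L)=0$, and the claim follows by resolving over $Z$.

So $Z$ has finite global dimension. It is nonzero by \cite{KK}, because $\varpi_i-\beta$ is a weight of the representation of highest weight $\varpi_i$. By \cite{SVV} it is a symmetric algebra, with a homogeneous trace of degree
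\[
(\alpha_0+\beta,\alpha_0+\beta)-2=(\beta,\beta)-2\beta_i .
\]
This is negative by \eqref{dominant}. A symmetric algebra of finite global dimension is semisimple. But a trace on a semisimple algebra vanishes on nilpotent elements, hence on all elements of nonzero degree. This is a contradiction.
\end{proof}

\section{Geometry of the Coulomb branch}

\subsection{The holomorphic symplectic form}

Put $\omega=\sum_ad\log x_a\wedge d\log y_a$ and $\Omega=\omega^d/d!$. Up to sign, $\Omega$ is the form used in \cite{ADLSZ} to grade Floer homology. For $\vartheta\in S^1$, let $\Sigma_\vartheta\subset Y$ be the closed set where some $y_a$ has argument $\vartheta$.

\begin{lemma}\label{form}
The form $\omega$ extends holomorphically to $Y$, and is exact on $Y\setminus\Sigma_\vartheta$. The form $\Omega$ is nowhere vanishing and logarithmic.
\end{lemma}
\begin{proof}
Take the branch of the logarithm cut along $\vartheta$. The $W$-invariant form $\zeta=-\sum\log y_a\,d\log x_a$ is a primitive of $\omega$. By flatness and Hartogs' theorem, we need only check regularity of $\zeta$, and nonvanishing of $\Omega$, in the two models of (C1).

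In the first model, the only possibly singular term of $\zeta$ is a multiple of $(\log y_a-\log y_b)\,d\log x_a$. This is a unit times $r\,dx_a$. The form $\Omega$ is a unit times $dx_a\wedge dr$ times the remaining logarithmic differentials.

In the second model $\zeta$ is regular on $\wt Y$. It is invariant under the reflection in $s=y_a-y_b$, so it descends to a regular form on $Y$. The form $\Omega$ vanishes to first order along $s=0$, so it descends to a nonvanishing form.

Finally, $\Omega$ is logarithmic because it pulls back to the invariant volume form of a torus.
\end{proof}

\begin{proposition}\label{topclass}
The class $[\omega]^d\in H^n(Y;\C)$ is a linear combination of the Poincar\'e duals of the $\tcal_\theta$.
\end{proposition}
\begin{proof}
Choose distinct angles $\vartheta_1,\dots,\vartheta_d$ away from the red points. By Lemma \ref{form}, $[\omega]$ lifts to cohomology supported on any one $\Sigma_{\vartheta_j}$. So $[\omega]^d$ lifts to cohomology supported on $\Sigma=\bigcap_j\Sigma_{\vartheta_j}$, which is the Borel--Moore group $H_n^{BM}(\Sigma)$.

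There are only $d$ coordinates $y_a$. On $\Sigma$ their arguments must therefore be exactly the $\vartheta_j$, and $\Sigma$ lies over $\mathbf T_O/W$. It has one component $\R^d\times(\C^*)^d$ for each way $\theta$ of labelling the $\vartheta_j$. The group $H^{BM}_{2d}$ of this component is spanned by $\R^d\times\R_{>0}^d=\tcal_\theta$.
\end{proof}

\subsection{The circle action}\label{s:circle}

The grading of the Coulomb branch algebra by total monopole charge gives a $\C^*$-action on $Y$. It fixes the $y_a$ and scales every $u_a$ with weight one. So it preserves $\Omega$, and $\wcal$ has weight one.

Let $Y_1=\wcal^{-1}(1)$. Then $\{\wcal\ne0\}\cong\C^*\times Y_1$, so $Y_1$ is smooth and connected. Writing $\Omega=d\log\wcal\wedge\Omega_1$ defines a nowhere vanishing logarithmic volume form on $Y_1$. Thus Lemma \ref{idempotents} applies to both $Y$ and $Y_1$.

We construct the Liouville structure from a $U(1)$-invariant K\"ahler potential. As usual, the part of the contact boundary where $|\wcal|$ is large is fibered by $\arg\wcal$, and the stop $\sigma\cong Y_1$ is one of the fibers. The group $U(1)$ acts by contactomorphisms. It moves $\sigma$ through these disjoint fibers, transversally to them and in the same sense as the Reeb flow. The perturbation making the Liouville form Morse is compactly supported, and does not affect this. We abbreviate
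\[
\fcal=\Fuk(Y,\sigma)=\Fuk(Y,\wcal),\qquad\fcal_0=\Fuk(Y).
\]
We write $\tcal\subset\fcal$ and $\tcal_0\subset\fcal_0$ for the full subcategories on the $\tcal_\theta$.

\section{Floer homologies without the stop}

\subsection{Inverting the dots}

Let $A_0$ be obtained from $A$ by inverting the central element $\prod_az_a$.

\begin{lemma}\label{dots}
The functor $\tcal\to\tcal_0$ is the localization $A\to A_0$. Statement (C2) holds in $\tcal_0$, with weights now ranging over $\Z$.
\end{lemma}
\begin{proof}
Without the stop, the product wrappings of (C2) turn both ends of each $u$-line indefinitely, just as they do for the $y$-lines. The stop enters the proof of (C2) only by making the winding numbers in $u$ nonnegative. Indeed, the filtration comes from positivity of intersections with the root divisor, and the triangles in question are products of triangles in cylinders. So (C2) holds with integer weights.

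On associated graded spaces, stop removal is then the inclusion of the diagrams with nonnegative weights, and a dot raises one weight by one. Hence the dots are invertible in $\tcal_0$. The induced map from $A_0$ is bijective on associated graded spaces, and therefore bijective.
\end{proof}

\subsection{Deformation by the symplectic form}

Restrict $CO[\omega]$ to $A_0$, and localize to $A^\circ$. By Morita invariance and the Hochschild--Kostant--Rosenberg theorem, $HH^*(A^\circ)$ is the algebra of polyvector fields on $\Spec R^\circ$. We obtain a bivector field $\pi$.

\begin{proposition}\label{bivector}
The bivector field $\pi$ is everywhere nondegenerate.
\end{proposition}
\begin{proof}
Fix $\theta$, and let $E=\End_{\fcal_0}(\tcal_\theta)$, so that $E[\delta^{-1}]=P^\circ\rtimes\wh W$. By (W4), $\pi$ is computed from the deformation $\wt E$ of $E$ which weights disks by $1+\epsilon\int\omega$. The disks themselves are unchanged, so $\wt E$ is again filtered by $\ell$ and graded by the $q_i$. A taut diagram from $\theta$ to itself with $\ell=0$ and all $q_i$-degrees zero is vertical. So the dots have lifts $\tilde z_a\in\wt E$ in the lowest filtration level, given by the same intersection points.

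Let $D=D_{v^\lambda}$ be the taut diagram in which strand $a$ winds $\lambda_a$ times and returns to its starting point. We claim that
\begin{equation}\label{commutator}
\tilde z_a\wt D=(1+\epsilon\kappa\lambda_a)\,\wt D\tilde z_a\qquad\text{modulo smaller }\ell,
\end{equation}
where $\kappa=\pm(2\pi i)^2$.

By (C2), each of the two products is computed by one triangle, which lifts to $\wt Y_O$, and they have the same output. Glue the triangles at corresponding corners, and cap their boundaries in the contractible branes and their wrapping isotopies. The result is a torus in $\wt Y_O$, and the two weights differ by the integral of $\omega$ over it. Its generating loops are those of the dot and of $D$.

On $\wt Y_O$ the form $\omega$ is a sum of products of closed one-forms, so the integral depends only on their periods along these loops. Along the dot, $d\log x_a$ has period $-2\pi i$, and all other periods vanish. Along $D$, the form $d\log y_a$ has period $2\pi i\lambda_a$. This proves \eqref{commutator}. The same argument for two dots shows that the $\tilde z_a$ commute exactly, since their products have no lower terms.

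Now let $\psi\in P^W$. It is central in $E$, so $\xi=\epsilon^{-1}[\psi(\tilde z),-]$ is a derivation of $E$, and extends to $P^\circ\rtimes\wh W$. On the center it is the Hamiltonian vector field of $\psi$ for $\pi$. It kills $P^\circ$, and therefore preserves the centralizer $P^\circ[\Z^I]$ of $P^\circ$. Thus $\xi(v^\lambda)=g_\lambda v^\lambda$, where $g_\lambda\in P^\circ[\Z^I]$ is additive in $\lambda$.

The crossing number of $v^\lambda$ is the seminorm $\ell(\lambda)=\sum|\lambda_a-\lambda_b|$, summed over pairs of equal label. By \eqref{commutator} and the basis theorem,
\[
g_\lambda=\kappa\sum_a\lambda_az_a\frac{\partial\psi}{\partial z_a}+\sum_{\nu:\ \ell(\lambda+\nu)<\ell(\lambda)}b_\nu v^\nu,\qquad b_\nu\in P^\circ .
\]
Suppose $b_\nu\ne0$. Since $g_{-\lambda}=-g_\lambda$, we also have $\ell(\lambda-\nu)<\ell(\lambda)$. This contradicts the triangle inequality $2\ell(\lambda)\le\ell(\lambda+\nu)+\ell(\lambda-\nu)$. So the second sum vanishes.

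The differentials of the functions $\psi$ span the same space as the $dz_a$ at every point of $\Spec P^\circ$. Hence on the \'etale cover $\Spec P^\circ[\Z^I]$ we have
\[
\{z_a,z_b\}=0,\qquad\{z_a,\log v_b\}=\begin{cases}\kappa z_a&a=b,\\0&a\ne b.\end{cases}
\]
Whatever the brackets among the $v_a$ may be, the Pfaffian is $\pm\prod_a\kappa z_a$. This is a unit.
\end{proof}

\begin{corollary}\label{generic}
Suppose $F$ is $\vec d$-minuscule. Then $\rho_0:\fcal_0^!|_{\tcal_0}\to A_0^!$ becomes an isomorphism after inverting $\delta$.
\end{corollary}
\begin{proof}
By (W3) and Proposition \ref{ACY}, both bimodules are isomorphic to $A_0[-n]$. So $\rho_0$ is multiplication by a central element $J_0$.

By Proposition \ref{topclass} and (W4), the image of $[\omega]^d$ in $SH^n(Y)$ is $OC$ of a class in $HH_0(\tcal_0)$. As $CO$ is multiplicative, the restriction of $(CO[\omega])^d$ to $\tcal_0$ lies in the image of \eqref{cardy}. It is therefore divisible by $J_0$. After localizing, $\pi^d\in J_0\cdot HH^n(A^\circ)$. But $HH^n(A^\circ)$ is the line bundle of top polyvector fields, and $\pi^d$ generates it by Proposition \ref{bivector}. So $J_0$ is a unit of $R^\circ$.
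\end{proof}

\section{Floer homologies with the stop}

\subsection{Duality}

The bimodule $\fcal^![n]$ is expected to be the functor of wrapping once past the stop. Kuo and Li prove this for cotangent bundles \cite{KuoLi}. We need only a weak form, which the circle action provides.

\begin{proposition}\label{duality}
The bimodule $\fcal^![n]$ is the graph of an autoequivalence $\Phi$ which fixes every Lagrangian brane, and acts as the identity on Floer homology. The resulting isomorphism $\tau_\fcal:\fcal^![n]|_\tcal\to A$ has $q$-degree $d$ and $q_i$-degrees $0$.
\end{proposition}
\begin{proof}
For $0<s<2\pi$, let $\Delta_s\subset Y^-\times Y$ be the graph of $e^{is}$. It is exact and cylindrical. At infinity in $\Delta_s$ both coordinates are at infinity, so it could meet the product stop only if $e^{is}\sigma$ met $\sigma$. Hence the $\Delta_s$ are isomorphic objects.

The rotation field and the Reeb field are transverse to $\sigma$ on the same side, and so are their convex combinations. Therefore $\Delta_s$, for $s$ near the two ends of the interval, is isotopic away from the stop to the two pushoffs $\Delta^\pm$. So $\Delta^+\cong\Delta^-$, up to a shift.

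By (W1), $\Hom(\Delta^-,-)$ is the diagonal bimodule, so $\Hom(-,\Delta^-)$ is $\fcal^!$. Apply (W1) also to $Y^-$. This reverses all morphisms and exchanges the pushoffs, and shows that $\Hom(-,\Delta^+)$ is the diagonal bimodule up to shift. The two applications may use different Floer data for the K\"unneth functor. We therefore compare them only on cohomology, where the K\"unneth map is canonical. We obtain, for some $n'$, isomorphisms
\[
H^*\bigl(\fcal^![n'](L,L')\bigr)\cong HW^*(L,L'),
\]
compatible with products on both sides.

The class corresponding to $1_{L'}$ gives a quasi-isomorphism from the Yoneda module of $L'$ to $\fcal^![n'](-,L')$. So $\fcal^![n']$ is the graph of a functor $\Phi$ with the stated properties. It preserves the linking disks, and so descends to an autoequivalence $\Phi_0$ of $\fcal_0$. Since $\fcal\to\fcal_0$ is a localization, $\fcal_0^!$ is induced from $\fcal^!$. Thus $\fcal_0^![n']$ is the graph of $\Phi_0$. Now (W3) gives $\tcal_\theta\cong\tcal_\theta[n'-n]$ in $\fcal_0$, and Lemma \ref{dots} forces $n'=n$.

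The gradings are defined by lifting branes to the covers given by the classes in (C3). The pushoffs $\Delta^\pm$ inherit lifts from the diagonal. The isotopy $\Delta_s$ carries one of these to the other, translated by the class of an orbit of $U(1)$. So the degree of $\tau_\fcal$ is that of an orbit, up to a sign depending only on conventions.

We read off the sign from $(\C^*,u)$. There the category is $\Perf\C[z]$, the dot $z$ runs once along the orbit, and $\C[z]^![1]=\C[z]\partial_z$. So the isomorphism to $\C[z]$ raises degree by the class of the orbit. In $Y$, an orbit turns each of the $d$ coordinates $u_a$ once and fixes the $y_a$. Its degree is thus that of $d$ dots.
\end{proof}

\begin{proposition}\label{factor}
If $F$ is $\vec d$-minuscule, then $\Perf A$ is a direct factor of $\fcal$.
\end{proposition}
\begin{proof}
Consider $\rho:\fcal^!|_\tcal\to A^!$. The composite $\tau_A\circ\rho\circ\tau_\fcal^{-1}$ is multiplication by a central element $J\in A$. The map $\rho$ preserves the gradings. So by Propositions \ref{ACY} and \ref{duality}, all degrees of $J$ are zero.

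Stop removal gives a commutative square
\[
\begin{array}{ccc}
\fcal^!|_\tcal&\xrightarrow{\ \rho\ }&A^!\\
\downarrow&&\downarrow\\
\fcal_0^!|_{\tcal_0}&\xrightarrow{\ \rho_0\ }&A_0^! .
\end{array}
\]
Both vertical maps are given by inverting the dots. On the right this holds because $A$ is smooth. On the left the map is, up to shift, $\Hom_\fcal(\tcal_\theta,\Phi\tcal_{\theta'})\to\Hom_{\fcal_0}(\tcal_\theta,\Phi_0\tcal_{\theta'})$, and we apply Lemma \ref{dots}. By Corollary \ref{generic}, $J$ is a unit of $R^\circ$.

A unit of $P^\circ[\Z^I]$ has the form $gv^\lambda$ with $g\in P^\circ$. Invariance under $W$ makes $\lambda$ constant on strands of each label. The vanishing of the $q_i$-degrees then gives $\lambda=0$. The generators (a)--(c) preserve $P\subset K$, so $g=J\cdot1$ is a polynomial. It has $q$-degree zero, so it is a nonzero constant. Thus $\rho$ is an isomorphism, and Lemma \ref{split} applies.
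\end{proof}

\subsection{Indecomposability}

\begin{proposition}\label{connected}
If $\fcal=\Perf A\times\bcal$, then $\bcal=0$.
\end{proposition}
\begin{proof}
Let $e\in HH^0(\fcal)$ be the projector onto $\bcal$. It descends to an idempotent of $HH^0(\fcal_0)=SH^0(Y)$, which vanishes on the nonzero objects $\tcal_\theta$. By Lemma \ref{idempotents} that idempotent is zero. So by (W1), $\bcal$ is contained in the subcategory generated by the image of $\iota$.

The circle action carries the positive pushoff of $\sigma$ to the negative one, so (W2) applies. The action is $2\pi$-periodic and preserves $\Omega$. Hence the monodromy is the identity of $Y_1$, with its trivial grading. The triangle $\iota^L\iota\to\mathrm{id}\to\mathrm{id}[2]$, together with (W3) for $Y_1$, gives an exact sequence
\[
SH^{-2}(Y_1)\to SH^0(Y_1)\to\Nat^0(\iota,\iota)\to SH^{-1}(Y_1).
\]
The outer terms vanish by Lemma \ref{idempotents}. The middle map is composition with $\iota$, and is therefore an isomorphism of rings. By the same lemma, $e$ acts on $\iota$ as $0$ or as $1$.

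Suppose it acts as $1$. Then the image of $\iota$ lies in $\bcal$, and is orthogonal to $\tcal$. So $\tcal\to\tcal_0$ is fully faithful, contradicting Lemma \ref{dots}. Hence $e$ vanishes on the image of $\iota$, and so on $\bcal$. Thus $\bcal=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

If (1) holds, then $A$ is homologically smooth by (W1), and so has finite global dimension. Proposition \ref{infinite} gives (2)$\Rightarrow$(3). Propositions \ref{factor} and \ref{connected} give (3)$\Rightarrow$(1). \qed

\medskip
Corollary \ref{hms} follows from the theorem and Proposition \ref{ACY}. For Corollary \ref{hms0}, take $F$ empty. Then $X$ is the unframed additive Coulomb branch, and the $\tcal_\theta$ generate $\fcal$, hence also its quotient $\fcal_0$. By Lemma \ref{dots} we get $\fcal_0\cong\Perf A_0$. Inverting $\prod z_a$ in the equivalence of Proposition \ref{ACY} finishes the proof. \qed

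\end{document}
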